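\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{introtheorem}{Theorem}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
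\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bS}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\op}{\mathsf{op}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\FSp}{\mathsf{FrSp}}
\newcommand{\Catp}{\mathsf{Cat}^{\mathrm p}}
\newcommand{\Catperf}{\mathsf{Cat}^{\mathrm{perf}}}
\newcommand{\Motp}{\mathsf{Mot}^{\mathrm p}}
\newcommand{\Motn}{\mathsf{Mot}^{\mathrm n}}
\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Nat}{\mathsf{Nat}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\Pro}{\mathsf{Pro}}
\newcommand{\Ar}{\mathsf{Ar}}
\newcommand{\Hyp}{\mathsf{Hyp}}
\newcommand{\Pn}{\mathsf{Pn}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\KR}{\mathsf{KR}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\KGW}{\mathbb{GW}}
\newcommand{\LL}{\mathsf L}
\newcommand{\Ln}{\mathsf L^{\mathrm n}}
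\newcommand{\THR}{\mathsf{THR}^{\phi}}
\newcommand{\TCR}{\mathsf{TCR}^{\phi}}
\newcommand{\qd}{\mathrm q}
\newcommand{\cof}{\mathsf{cof}}
\newcommand{\eq}{\mathsf{eq}}
\DeclareMathOperator*{\colim}{colim}

\title[Normal Poincar\'e motives and Frobenius $C_2$-spectra]{An equivalence between normal Poincar\'e motives and Frobenius $C_2$-spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geometric fixed points of real topological Hochschild homology form the universal finitary localizing invariant of Poincar\'e $\infty$-categories that vanishes on quadratic Poincar\'e structures. This determines how real algebraic $K$-theory, and every finitary localizing invariant, depends on the genuine refinement of a duality. We also prove that the $\infty$-category of Poincar\'e motives is rigid.
\end{abstract}

\maketitle

\tableofcontents

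\section{Introduction}

Over a ring in which $2$ is a unit, a duality determines the notion of form. Over a general ring, quadratic, even and symmetric forms have different $K$-theories, and the current frameworks for hermitian $K$-theory record the choice between them as an extra datum. For Calm\`es et al.\ \cite{I,II,IV} this datum is a quadratic functor on a stable $\infty$-category. For Heine, Spitzweck and Verdugo \cite{HSV1} it is a genuine refinement of the duality. In the stable case the two kinds of input are equivalent, and the resulting real $K$-theories are compared in \cite{HSV2}.

Both frameworks raise the question of how the extra datum affects the outcome. In this paper we answer it, for real $K$-theory and for all finitary localizing invariants at once.

Let $\Catp$ be the $\infty$-category of small idempotent complete Poincar\'e $\infty$-categories. By an \emph{invariant} we mean a functor from $\Catp$ to a presentable stable $\infty$-category that preserves filtered colimits and sends Karoubi sequences to cofiber sequences. Every duality has an initial refinement, the quadratic one, so every $\cC\in\Catp$ receives a map $\cC^\qd\to\cC$. The contribution of the refinement to an invariant $E$ is the cofiber of $E(\cC^\qd)\to E(\cC)$. It is a \emph{normal} invariant, that is, it vanishes on all $\cC^\qd$. For Grothendieck-Witt theory it is normal $L$-theory $\Ln$.

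Call a genuine $C_2$-spectrum $T$, together with an equivalence $T^e\simeq T^{\phi C_2}$ between its underlying spectrum and its geometric fixed points, a \emph{Frobenius $C_2$-spectrum}. These form a symmetric monoidal $\infty$-category $\FSp$. Every $\cC\in\Catp$ has an associated Frobenius $C_2$-spectrum $\THR(\cC)$. For the perfect modules over a ring spectrum $A$ with genuine anti-involution its underlying spectrum is $A^{\phi C_2}\otimes_AA^{\phi C_2}$, the geometric fixed points of real topological Hochschild homology. Our main result is the following.

\begin{introtheorem}[Theorem \ref{thm:main}]\label{intro:main}
The functor $\THR\colon\Catp\to\FSp$ is the universal normal invariant. It induces a symmetric monoidal equivalence
$$\Motn\simeq\FSp$$
between normal Poincar\'e motives and Frobenius $C_2$-spectra.
\end{introtheorem}

Informally, the theorem says:

\vspace{0.5em}
\begin{center}
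\emph{Modulo quadratic structures, a Poincar\'e motive is a $C_2$-spectrum with a Frobenius.}
\end{center}
\vspace{0.5em}

We know of no comparable description of the localizing motives of \cite{BGT}. Theorem \ref{intro:main} does not compute $E(\cC^\qd)$, but it gives a closed formula for the rest of $E(\cC)$.

\begin{introtheorem}[Corollary \ref{cor:formula}]\label{intro:formula}
For every invariant $E\colon\Catp\to\Sp$ there is a unique Frobenius $C_2$-spectrum $Z$ with a natural cofiber sequence
$$E(\cC^\qd)\longrightarrow E(\cC)\longrightarrow \eq\Big((Z\otimes\THR(\cC))^{C_2}\rightrightarrows (Z\otimes\THR(\cC))^{e}\Big).$$
\end{introtheorem}

The proof of Theorem \ref{intro:main} has two ingredients. The first concerns the target $\Motp$ of the universal invariant, with no normality condition.

\begin{introtheorem}[Theorem \ref{thm:rigid}]\label{intro:rigid}
The symmetric monoidal $\infty$-category $\Motp$ is rigid. Every invariant $\Catp\to\Sp$ is Karoubi-Grothendieck-Witt theory with coefficients in a unique Poincar\'e motive.
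\end{introtheorem}

The universal properties of \cite{II,IV,HSV1,HSV3} describe the maps from hermitian $K$-theory to other theories. Theorem \ref{intro:rigid} describes the other invariants themselves. It is the hermitian counterpart of Efimov's rigidity theorem \cite{Efimov}, and the strategy of resolving by nuclear $\infty$-categories is his. What we add is that nuclearity of a Poincar\'e $\infty$-category can be tested without its quadratic functor, and a resolution that respects this functor.

The second ingredient computes the maps out of the unit of $\Motn$. Write $\TCR(\cC)$ for the equalizer of $\THR(\cC)^{C_2}\rightrightarrows\THR(\cC)^e$.

\begin{introtheorem}[Theorem \ref{thm:Ln}]\label{intro:Ln}
There is a natural equivalence $\Ln(\cC)\simeq\TCR(\cC)$. Thus the cofiber of $\KR(\cC^\qd)\to\KR(\cC)$ has trivial underlying spectrum and geometric fixed points $\TCR(\cC)$.
\end{introtheorem}

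We claim no priority for the statement of Theorem \ref{intro:Ln}. For chain complexes it goes back to Weiss' twisted $Q$-groups \cite{Weiss}, and the case of the sphere spectrum is due to Weiss and Williams \cite{WW}. Dotto, Moi and Patchkoria \cite{DMP} show that for bounded below ring spectra the equalizer gives the geometric fixed points of $2$-typical real topological cyclic homology. That these agree with normal $L$-theory was conjectured by Nikolaus, and a proof has been announced by Harpaz, Nikolaus and Shah \cite{HNS}. Since that work is still listed as forthcoming in \cite{IV}, we give a complete proof, based on the normal complexes of Ranicki \cite{Ranicki} and Weiss. We define $\THR$ and $\TCR$ directly, and neither construct nor use real cyclotomic spectra.

\section{Background}

In this section we fix notation and state the results that we quote. We write $\hom$ for mapping spectra and $\Catperf$ for the $\infty$-category of small idempotent complete stable $\infty$-categories. An exact functor $f$ induces an adjunction $f_!\dashv f^*$ on ind-objects, and both adjoints preserve colimits.

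\subsection{Poincar\'e $\infty$-categories}

We denote a Poincar\'e $\infty$-category $(\cC,Q)$ by $\cC$, its duality by $D$, and $(\cC,\Sigma^nQ)$ by $\cC^{[n]}$. The quadratic functor $Q\colon\cC^\op\to\Sp$ has a bilinear part $B(x,y)\simeq\hom(x,Dy)$ and a linear part $\Lambda$, and there is a natural pullback square \cite[Section 1.3]{I}
\begin{equation}\label{eq:square}
\begin{tikzcd}
Q(x)\ar[r,"\ell"]\ar[d] & \Lambda(x)\ar[d]\\
B(x,x)^{hC_2}\ar[r] & B(x,x)^{tC_2}.
\end{tikzcd}
\end{equation}
It defines a genuine $C_2$-spectrum $\widetilde Q(x)$ with underlying spectrum $B(x,x)$, fixed points $Q(x)$ and geometric fixed points $\Lambda(x)$. For $q\in\Omega^\infty Q(x)$ we write $q_\sharp\colon x\to Dx$ for its image in $B(x,x)$.

\begin{notation}
We write $\Lambda=\hom(-,\lambda)$ with $\lambda=\lambda_\cC\in\Ind(\cC)$. A Poincar\'e functor $f\colon\cC\to\cD$ induces a map $f_!\lambda_\cC\to\lambda_\cD$.

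For a map $\Lambda'\to\Lambda$ of exact functors, $Q\times_\Lambda\Lambda'$ is a Poincar\'e structure with the same duality and with linear part $\Lambda'$. The case $\Lambda'=0$ is $\cC^\qd$.
\end{notation}

The following facts are found in \cite[Sections 2.3, 2.4, 5.1, 5.2, 6.1--6.3, 7.2]{I} and \cite[Section 2.2]{II}. They are stated there without idempotent completeness. They carry over to $\Catp$ once colimits and tensor products are idempotent completed.

\begin{enumerate}
\item The $\infty$-category $\Catp$ is complete and cocomplete. The forgetful functor to $\Catperf$ has $\Hyp(\cK)=\cK\times\cK^\op$ as both left and right adjoint, and $\Hyp(\cK)$ has linear part zero. The quadratic functor of a limit is the limit of the restrictions. That of a colimit is the colimit of the left Kan extensions.

\item The $\infty$-category $\Catp$ is closed symmetric monoidal, and the forgetful functor preserves tensor products and internal homs. The duality, bilinear part and linear part of $\cC\otimes\cD$ are the tensor products of those of $\cC$ and $\cD$. The unit $\one$ has underlying $\infty$-category $\Sp^\omega$ and $\lambda_\one=\bS$. It corepresents the space $\Pn$ of Poincar\'e objects, which preserves filtered colimits. We write $\Fun(\cB,\cC)$ for the internal hom and $\cB^\vee=\Fun(\cB,\one)$.

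\item The arrow category $\Ar(\cC)$ is a Poincar\'e $\infty$-category with
$$Q_{\mathrm{ar}}(x\to y)=Q(x)\times_{B(x,x)}B(y,x).$$
Its duality sends $x\to y$ to $Dy\to Dx$, and its linear part is $\Lambda(x)$. A form is Poincar\'e exactly when its component $y\to Dx$ is an equivalence. So $\Pn(\Ar(\cC))$ is the space of pairs $(x,q)$ with $q\in\Omega^\infty Q(x)$, the underlying arrow being $q_\sharp$.

\item The first level $\cQ_1(\cC)$ of the hermitian $Q$-construction is the Poincar\'e $\infty$-category of spans $x_0\leftarrow x_{01}\to x_1$ with quadratic functor $Q(x_0)\times_{Q(x_{01})}Q(x_1)$. Its bilinear and linear parts are the analogous pullbacks. A Poincar\'e object of $\cQ_1(\cC)$ is a \emph{bordism} between its two ends.
\end{enumerate}

By (2) we have $\cC^\qd\simeq\one^\qd\otimes\cC$.

\subsection{Invariants}

An exact functor is a \emph{Karoubi projection} if it is a Verdier quotient followed by idempotent completion. Karoubi projections are closed under composition. The essentially surjective ones are the Verdier projections, and these are closed under pullback \cite[Appendix A]{II}.

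\begin{definition}
A Poincar\'e functor $i\colon\cA\to\cC$ is an \emph{inclusion} if it is fully faithful and $\lambda_\cA\to i^*\lambda_\cC$ is an equivalence. A Poincar\'e functor $p\colon\cC\to\cE$ is a \emph{projection} if it is a Karoubi projection and $p_!\lambda_\cC\to\lambda_\cE$ is an equivalence. A \emph{Karoubi sequence} $\cA\to\cC\to\cE$ consists of a projection and the inclusion of its kernel.
\end{definition}

The analogous conditions on bilinear parts hold automatically. So the definition asks that $Q_\cA$ be the restriction and $Q_\cE$ the left Kan extension of $Q_\cC$, and these are the Poincar\'e-Karoubi sequences of \cite{II,IV}. They are the cofiber sequences in $\Catp$ whose first map is an inclusion. An example is the metabolic sequence \cite[Section 1.2]{II}
\begin{equation}\label{eq:met}
\cC\longrightarrow\Ar(\cC)\longrightarrow\cC^{[1]}.
\end{equation}
Tensoring with a fixed object preserves Karoubi sequences. This is standard for the underlying $\infty$-categories, and the conditions on linear parts follow from (2).

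\begin{definition}
Let $\cV$ be a presentable stable $\infty$-category. A functor $E\colon\Catp\to\cV$ is \emph{localizing} if $E(0)=0$ and $E$ sends Karoubi sequences to cofiber sequences. It is an \emph{invariant} if it also preserves filtered colimits. An invariant is \emph{normal} if $E(\cC)=0$ whenever $\lambda_\cC=0$.
\end{definition}

\begin{remark}\label{rem:normaleq}
Let $i\colon\cA\to\cC$ be an inclusion such that $i_!\lambda_\cA\to\lambda_\cC$ is an equivalence. Then its cofiber has linear part $p_!i_!\lambda_\cA=0$. So every normal invariant inverts $i$.
\end{remark}

We write $\mathsf K$ and $\mathbb K$ for connective and nonconnective $K$-theory, and $\KR$ for the real $K$-theory spectrum of \cite{II}.

\begin{theorem}[{\cite[Section 4]{II}, \cite[Introduction]{IV}}]\label{thm:quoted}\leavevmode
\begin{enumerate}
\item There is a natural cofiber sequence $\mathsf K_{hC_2}\to\GW\to\LL$. The underlying spectrum of $\KR$ is $\mathsf K$ and its geometric fixed points are $\LL$. The functor $\LL$ preserves filtered colimits and vanishes on $\Ar(\cC)$, and $\LL_0(\cC)$ is the set of bordism classes of Poincar\'e objects.
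\item There is a localizing functor $\KGW$ under $\GW$ such that, for every localizing $E\colon\Catp\to\Sp$, evaluation at the class of the tautological Poincar\'e object of $\one$ is an equivalence $\Nat(\KGW,E)\simeq\Omega^\infty E(\one)$.
\item The cofiber of $\GW\to\KGW$ is naturally equivalent to that of $\mathsf K^{hC_2}\to\mathbb K^{hC_2}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:KGW}
The functor $\KGW$ is an invariant, and
$$\Ln(\cC)\coloneqq\cof\big(\LL(\cC^\qd)\to\LL(\cC)\big)\simeq\cof\big(\KGW(\cC^\qd)\to\KGW(\cC)\big)$$
is a normal invariant.
\end{corollary}

\begin{proof}
By (1), $\GW$ preserves filtered colimits. The cofiber in (3) is $(\tau_{<0}\mathbb K)^{hC_2}$. It preserves filtered colimits, since $(-)^{hC_2}$ preserves filtered colimits of coconnective spectra. The two displayed cofibers agree by (1) and (3), because $\cC^\qd\to\cC$ is an equivalence on $\mathsf K$ and on $\mathbb K$.
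\end{proof}

\subsection{Rigid $\infty$-categories}

\begin{definition}\label{def:traceclass}
A map $f\colon X\to X'$ in a symmetric monoidal $\infty$-category is \emph{trace class} if there are an object $Z$ and maps $\xi\colon\one\to Z\otimes X'$ and $\epsilon\colon X\otimes Z\to\one$ with $f\simeq(\epsilon\otimes X')\circ(X\otimes\xi)$. An object is \emph{basic nuclear} if it is a sequential colimit along trace class maps.
\end{definition}

If the monoidal structure is closed, one can always take $Z=X^\vee$ with the evaluation map. Symmetric monoidal functors preserve trace class maps.

\begin{theorem}[{\cite{Ramzi}, \cite[Chapter 1, Section 9]{GR}}]\label{thm:criterion}
A presentably symmetric monoidal stable $\infty$-category $\cV$ is rigid if and only if its unit is compact and it is generated under colimits by basic nuclear objects. In this case $M\mapsto\hom(\one,M\otimes-)$ is an equivalence from $\cV$ to the $\infty$-category $\Fun^{\mathrm L}(\cV,\Sp)$ of colimit preserving functors.
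\end{theorem}

\section{Poincar\'e motives}

In this section we construct the universal invariant and the universal normal invariant, following the pattern of \cite{BGT}. A theory of Poincar\'e motives has also been announced by Calm\`es et al.

\begin{lemma}\label{lem:generators}
The objects $\one$ and $\cH\coloneqq\Hyp(\Ar(\Sp^\omega))$ are compact and dualizable, and they generate $\Catp$. The compact objects of $\Catp$ are obtained from these two by finite colimits and retracts, and they are closed under tensor products.
\end{lemma}

\begin{proof}
The two objects corepresent $\Pn(\cC)$ and $\Ar(\cC)^\simeq$, so they are compact.

Suppose that both functors invert a Poincar\'e functor. It is then an equivalence on underlying $\infty$-categories. We may view it as a map $Q\to Q'$ of Poincar\'e structures with the same duality, so its cofiber $C$ is an exact functor. The fiber of $\Pn(\cC)\to\cC^\simeq$ over $z=x\oplus Dx$ is a union of components of $\Omega^\infty Q(z)$, and it contains the hyperbolic form. So $Q(z)\to Q'(z)$ is bijective on $\pi_n$ for $n\geq1$, and hence $\pi_2C(x)=0$. As $x$ is arbitrary and $C$ is exact, $C=0$. Thus the two objects detect equivalences. Since $\Catp$ is cocomplete, they generate it, and the description of the compact objects follows.

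The natural map $\Hyp(\cK\otimes\cC)\to\Hyp(\cK)\otimes\cC$ is an underlying equivalence between objects with linear part zero, hence an equivalence. By adjunction $\Fun(\Hyp(\cK),\cC)\simeq\Hyp(\Fun^{\mathrm{ex}}(\cK,\cC))$. So both sides of $\cH^\vee\otimes\cC\to\Fun(\cH,\cC)$ have linear part zero. This map is an underlying equivalence, because $\Ar(\Sp^\omega)\times\Ar(\Sp^\omega)^\op$ is dualizable in $\Catperf$. Hence $\cH$ is dualizable. It follows that $\cH\otimes-$ preserves compact objects, and then so does $\cB\otimes-$ for every compact $\cB$.
\end{proof}

\begin{construction}\label{con:mot}
Let $\cM$ be the $\infty$-category of presheaves of spectra on the compact objects of $\Catp$, with Day convolution. The stabilized restricted Yoneda functor $y\colon\Catp\to\cM$ is symmetric monoidal and preserves filtered colimits. Consider the localizing subcategory generated by $y(0)$ and by the cofibers of the maps
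$$y(\cC)\sqcup_{y(\cA)}y(0)\longrightarrow y(\cE)$$
for all Karoubi sequences $\cA\to\cC\to\cE$. It is a tensor ideal, because tensor products preserve Karoubi sequences.

It is also generated by a set. Indeed, write $\cC$ as a filtered colimit of compact objects $\cC_j$. Then $\cA\to\cC$ is the colimit of the inclusions of the full preimages $\cA_j\subset\cC_j$ of $\cA$, so the sequences with compact middle term suffice.

We define $\Motp$ as the quotient of $\cM$ by this ideal, and obtain a symmetric monoidal invariant $U\colon\Catp\to\Motp$. By construction, invariants with values in $\cV$ correspond to colimit preserving functors $\Motp\to\cV$. The same holds for symmetric monoidal invariants and functors.
\end{construction}

\begin{proposition}\label{prop:corep}
The unit of $\Motp$ is compact, and $\hom(\one,U(\cC))\simeq\KGW(\cC)$. The identity of $\one$ corresponds to the class of the tautological Poincar\'e object.
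\end{proposition}

\begin{proof}
Let $G\colon\Motp\to\Sp$ be the colimit preserving extension of $\KGW$, and let $\Phi\colon\Motp\to\Sp$ be any exact functor. The space $\Nat(G,\Phi)$ is unchanged by each of the following restrictions:
\begin{itemize}
\item to $\cM$, because $\cM\to\Motp$ is a localization;
\item then to $\cM^\omega$, because the source preserves filtered colimits;
\item then to the compact objects of $\Catp$, because they generate $\cM^\omega$ freely as an idempotent complete stable $\infty$-category.
\end{itemize}
Since $\KGW$ is left Kan extended from compact objects, the result is $\Nat(\KGW,\Phi U)$. The functor $\Phi U$ is localizing, so this is $\Omega^\infty\Phi(\one)$ by Theorem \ref{thm:quoted}(2). The Yoneda lemma gives $G\simeq\hom(\one,-)$.
\end{proof}

\begin{definition}\label{def:motn}
Let $\one^{\mathrm n}$ be the cofiber of $U(\one^\qd)\to\one$. Since $\one^\qd\otimes\one^\qd\to\one^\qd$ is an equivalence, $\one^{\mathrm n}$ is an idempotent algebra. The $\infty$-category of \emph{normal motives} is the smashing localization $\Motn\subset\Motp$ consisting of the $\one^{\mathrm n}$-modules.
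\end{definition}

The kernel of this localization is generated by the motives $U(\cC^\qd)$. So $\one^{\mathrm n}\otimes U$ is the universal normal invariant. By Corollary \ref{cor:KGW} and Proposition \ref{prop:corep},
\begin{equation}\label{eq:Lncorep}
\hom(\one,\one^{\mathrm n}\otimes U(\cC))\simeq\Ln(\cC).
\end{equation}

\section{Rigidity of Poincar\'e motives}

The aim of this section is to prove the following result.

\begin{theorem}\label{thm:rigid}
The $\infty$-categories $\Motp$ and $\Motn$ are rigid. The functor
$$M\longmapsto\hom(\one,M\otimes U(-))$$
is an equivalence from $\Motp$ to the $\infty$-category of invariants $\Catp\to\Sp$.
\end{theorem}

\subsection{Nuclear Poincar\'e $\infty$-categories}

\begin{lemma}\label{lem:cells}
Let $\cB,\cC\in\Catp$ with $\cB$ compact.
\begin{enumerate}
\item The canonical map $\cB^\vee\otimes\cC\to\Fun(\cB,\cC)$ is an inclusion.
\item Every exact functor $\cB\to\cC$ is a compact object of $\Fun^{\mathrm{ex}}(\cB,\Ind(\cC))$.
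\end{enumerate}
\end{lemma}

\begin{proof}
For $\cB=\one$ and $\cB=\cH$, statement (1) holds by dualizability. So does (2), since the $\infty$-categories in question are $\Ind(\cC)$ and $\Ar(\Ind(\cC))^{\times2}$. Both statements pass to retracts. By Lemma \ref{lem:generators} it remains to treat a finite colimit $\cB=\colim\cB_j$ of objects for which they hold.

The map in (1) is then the composite
$$(\lim\cB_j^\vee)\otimes\cC\longrightarrow\lim(\cB_j^\vee\otimes\cC)\longrightarrow\lim\Fun(\cB_j,\cC).$$
The second map is a limit of inclusions, hence an inclusion. For the first it suffices to compare mapping spectra and linear parts on pure tensors, as these generate the source as a thick subcategory. Linear parts commute with finite limits of quadratic functors. So both comparison maps have the form $(\lim X_j)\otimes Y\to\lim(X_j\otimes Y)$ for a finite diagram of spectra, and they are equivalences.

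For (2), the $\infty$-category $\Fun^{\mathrm{ex}}(\cB,\Ind(\cC))$ is the finite limit of the $\Fun^{\mathrm{ex}}(\cB_j,\Ind(\cC))$ along colimit preserving functors. An object of such a limit with compact components is compact.
\end{proof}

\begin{definition}
An exact functor $\cB\to\cK$ has \emph{finite rank} if it lies in the thick subcategory generated by the functors $g(-)\otimes x$, where $g\colon\cB\to\Sp^\omega$ is exact and $x\in\cK$. We call $\cK\in\Catperf$ \emph{nuclear} if, for every compact $\cB\in\Catp$, every exact functor $\cB\to\cK$ has finite rank. A Poincar\'e $\infty$-category is nuclear if its underlying $\infty$-category is.
\end{definition}

The definition ignores the quadratic functor of the target. The next result shows that nothing is lost.

\begin{proposition}\label{prop:nuclear}
Let $\cA\in\Catp$ be nuclear. Every Poincar\'e functor from a compact object to $\cA$ is trace class, and $\cA$ is a filtered colimit of basic nuclear objects of $\Catp$.
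\end{proposition}

\begin{proof}
A Poincar\'e functor $f\colon\cB\to\cA$ is a Poincar\'e object of $\Fun(\cB,\cA)$. For compact $\cB$, Lemma \ref{lem:cells}(1) identifies $\cB^\vee\otimes\cA$ with the full Poincar\'e subcategory of finite rank functors. So $f$ lifts to a map $\one\to\cB^\vee\otimes\cA$, and it is trace class.

Write $\cA=\colim_{j\in J}\cB_j$ with $J$ a directed poset and each $\cB_j$ compact. The functors $\Pn(\cB_j^\vee\otimes-)$ and $\map(\cB_j,-)$ preserve filtered colimits. So for each $j$ there is $k(j)\geq j$ such that $\cB_j\to\cB_{k(j)}$ is trace class. The countable directed subsets $J'\subset J$ that are closed under $k$ form a directed set with union $J$. Each has a cofinal sequence with $j_{n+1}\geq k(j_n)$. Hence each $\colim_{j\in J'}\cB_j$ is basic nuclear, and $\cA$ is their colimit.
\end{proof}

The following lemma is a version of an inheritance property from \cite{Efimov}.

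\begin{lemma}\label{lem:sub}
A thick subcategory $i\colon\cA\subset\cR$ of a nuclear $\infty$-category is nuclear.
\end{lemma}

\begin{proof}
Let $f\colon\cB\to\cA$ be exact, with $\cB$ compact. Then $if$ has finite rank. So $f\simeq i^*if$ lies in the thick subcategory of $\Fun^{\mathrm{ex}}(\cB,\Ind(\cA))$ generated by the functors $g(-)\otimes i^*x$ with $x\in\cR$. Each of these is a filtered colimit of functors $g(-)\otimes a$ with $a\in\cA$. Hence $f$ lies in the localizing subcategory generated by the $g(-)\otimes a$. By Lemma \ref{lem:cells}(2) these functors and $f$ are compact. So $f$ lies in the thick subcategory that they generate \cite[Lemma 2.2]{Neeman}.
\end{proof}

\subsection{Nuclear resolutions}

\begin{proposition}\label{prop:resolution}
Every $\cC\in\Catp$ fits into a Karoubi sequence $\cA\to\cR\to\cC$ with $\cA$ and $\cR$ nuclear.
\end{proposition}

\begin{proof}
We first resolve the underlying $\infty$-category. For a small $\infty$-category $I$ let $\St(I)=\Fun(I^\op,\Sp)^\omega$ be the free object of $\Catperf$ on $I$. Every small $\infty$-category is a localization of a poset \cite{BK}, \cite[Section 6.3.7]{Kerodon}. Choose such a localization $I\to\cC$ and consider
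$$p\colon\cK\coloneqq\St(I)\longrightarrow\St(\cC)\longrightarrow\cC.$$
By the universal properties, both functors are Karoubi projections. The first kills the cofibers of the inverted arrows. The second kills the image of the zero object and the total cofibers of the images of pushout squares. The composite is essentially surjective, so $p$ is a Verdier projection.

The $\infty$-category $\cK$ is the filtered colimit of the $\St(I')=\Fun(I'^{\op},\Sp^\omega)$ over the finite subposets $I'\subset I$. Filtering by supports shows that the identity of $\St(I')$ is a finite extension of functors that factor through $\Sp^\omega$. The same then holds for $\St(I')^\op$. A compact object of $\Catp$ is compact in $\Catperf$, because $\Hyp$ preserves filtered colimits. Hence $\cK$ and $\cK^\op$ are nuclear.

Now consider the Poincar\'e functor $\Ar(\cC^{[-1]})\to\Hyp(\cC)$ adjoint to the source functor. It sends $x\to y$ to $(x,Dy)$, where $D$ is the duality of $\cC^{[-1]}$. Define $\cR$ by the pullback
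\[
\begin{tikzcd}
\cR\ar[r]\ar[d,"\pi"'] & \Hyp(\cK)\ar[d,"\Hyp(p)"]\\
\Ar(\cC^{[-1]})\ar[r] & \Hyp(\cC).
\end{tikzcd}
\]
Then $\pi$ is a Verdier projection. The two hyperbolic terms have linear part zero, so $\lambda_\cR$ is $\pi^*$ of the linear part of $\Ar(\cC^{[-1]})$. As $\pi_!\pi^*\simeq\id$, the map $\pi$ is a projection. Composing it with the projection in \eqref{eq:met} gives a projection $\cR\to\cC$. Let $\cA$ be its kernel.

An object of $\cR$ is a triple $(a,b,f)$ with $a\in\cK$, $b\in\cK^\op$ and $f\colon pa\to Dpb$. The natural cofiber sequence
$$(0,b,0)\longrightarrow(a,b,f)\longrightarrow(a,0,0)$$
exhibits the identity of $\cR$ as an extension of functors that factor through $\cK^\op$ and $\cK$. So $\cR$ is nuclear, and $\cA$ is nuclear by Lemma \ref{lem:sub}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The motives $U(\cC)$ generate $\Motp$ under colimits and shifts. By Proposition \ref{prop:resolution}, so do the motives of nuclear Poincar\'e $\infty$-categories. These are colimits of basic nuclear motives by Proposition \ref{prop:nuclear}, since $U$ is symmetric monoidal and preserves filtered colimits. Shifts of basic nuclear motives are basic nuclear, and the unit is compact by Proposition \ref{prop:corep}. So Theorem \ref{thm:criterion} applies. Both of its conditions pass to the smashing localization $\Motn$.
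\end{proof}

\section{The Frobenius \texorpdfstring{$C_2$}{C2}-spectrum of a Poincar\'e \texorpdfstring{$\infty$}{infinity}-category}

In this section we construct $\THR$ and show that it is a symmetric monoidal normal invariant.

\subsection{Frobenius $C_2$-spectra}

\begin{definition}
The $\infty$-category $\FSp$ of \emph{Frobenius $C_2$-spectra} is the equalizer of the symmetric monoidal left adjoints
$$(-)^e,\ (-)^{\phi C_2}\colon\Sp^{C_2}\longrightarrow\Sp.$$
We write $\Gamma(T)\coloneqq\hom(\one,T)=\eq(T^{C_2}\rightrightarrows T^e)$. One of the two maps forgets the fixed points, and the other is $T^{C_2}\to T^{\phi C_2}\simeq T^e$.
\end{definition}

The $\infty$-category $\FSp$ is stable and presentably symmetric monoidal. The functor $T\mapsto T^e$ is symmetric monoidal and conservative. Both it and $\Gamma$ preserve colimits.

\begin{remark}
By isotropy separation, a Frobenius $C_2$-spectrum is the same as a spectrum $T$ with $C_2$-action together with a map of spectra $\varphi_T\colon T\to T^{tC_2}$. In these terms
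\begin{equation}\label{eq:homs}
\hom_{\FSp}(S,T)\simeq\eq\big(\hom(S,T)^{hC_2}\rightrightarrows\hom(S,T^{tC_2})\big),
\end{equation}
where the two maps send $f$ to $\varphi_Tf$ and to $f^{tC_2}\varphi_S$.
\end{remark}

\subsection{The construction}

We extend $Q$, $\widetilde Q$, $B$ and $\Lambda$ from $\cC^\op$ to $\Ind(\cC^\op)=\Pro(\cC)^\op$ by filtered colimits.

\begin{definition}
The \emph{Wu object} of $\cC$ is the pro-object $w=w_\cC\coloneqq D\lambda$. It comes with an equivalence $B(-,w)\simeq\Lambda$. We define
$$\THR(\cC)\coloneqq\widetilde Q(w),$$
equipped with the equivalence $\widetilde Q(w)^e=B(w,w)\simeq\Lambda(w)=\widetilde Q(w)^{\phi C_2}$. We put $\TCR(\cC)\coloneqq\Gamma(\THR(\cC))$.
\end{definition}

\begin{example}
For the perfect modules over a ring spectrum $A$ with genuine anti-involution one has $\widetilde Q(x)=A\otimes_{NA}N(Dx)$ and $\lambda=A^{\phi C_2}$, where $N$ is the norm. So $\THR$ is $A\otimes_{NA}N(A^{\phi C_2})$, and $\TCR$ is the equalizer considered in \cite{DMP}. This explains the notation and is not used below.
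\end{example}

\begin{notation}
For $x,y\in\Ind(\cC)$ we put $\langle x,y\rangle\coloneqq B(Dx,Dy)$. This pairing is symmetric and preserves colimits in each variable. It equals $\hom(Dx,y)$ when $x\in\cC$. We have $\THR(\cC)^e=\langle\lambda,\lambda\rangle$.
\end{notation}

\begin{proposition}\label{prop:monoidal}
The construction refines to a symmetric monoidal functor $\THR\colon\Catp\to\FSp$.
\end{proposition}

\begin{proof}
A Poincar\'e functor $f\colon\cC\to\cD$ gives a map $w_\cD\to fw_\cC$, dual to $f_!\lambda_\cC\to\lambda_\cD$. It will act by $\widetilde Q_\cC(w_\cC)\to\widetilde Q_\cD(fw_\cC)\to\widetilde Q_\cD(w_\cD)$. We make this coherent, along with its multilinear version.

Let $\cU^\otimes\to(\Catp)^\otimes$ be the cocartesian fibration of $\infty$-operads classified by the lax symmetric monoidal functor $\cC\mapsto\cC^\op$. Call a family of functors $\cC^\op\to\Sp$ \emph{multiplicative} if it is given by a lax symmetric monoidal functor $\cU\to\Sp$. By \cite[Section 2.2.6]{HA}, this is the same as a lax symmetric monoidal section of the fibration with fibers $\Fun(\cC^\op,\Sp)$, in which transport is external product followed by left Kan extension. We use the same word for several variables and for other targets.

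Left Kan extension along the diagonal, exact and biexact approximation, and left Kan extension to $\Ind(\cC^\op)$ are monoidal transformations between such fibrations. By \cite[Section 7.3.2]{HA}, they and their fiberwise right adjoints preserve multiplicative families, and the units of these adjunctions are multiplicative.

The family $Q$ is multiplicative by the definition of the tensor product \cite[Section 5.2]{I}. Its exact approximation is $\Lambda$. Its left Kan extension along the diagonal is $Q(x\oplus y)$, whose biexact approximation is $B$, compatibly with the flip. The two maps out of $Q$ in \eqref{eq:square} are the corresponding units. The Tate construction is lax symmetric monoidal and $B(x,x)^{tC_2}$ is exact in $x$. So the universal property of $\Lambda$ makes the whole square \eqref{eq:square} multiplicative. Hence $\widetilde Q$ is multiplicative, and so is its extension to pro-objects.

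Currying $B$ gives a lax symmetric monoidal functor $y\mapsto B(-,y)$ from $\cU$ to the fibration with fibers $\Fun^{\mathrm{ex}}(\cC^\op,\Sp)=\Ind(\cC)$. It preserves cocartesian edges, because Poincar\'e functors and tensor products commute with the dualities. So it extends to a monoidal natural equivalence $\Ind(\cC^\op)\simeq\Ind(\cC)$. Transporting $\lambda$ along it makes $w$ a lax symmetric monoidal section, with a multiplicative equivalence $B(-,w)\simeq\Lambda$. Evaluating $\widetilde Q$ and this equivalence on the section $w$ gives a lax symmetric monoidal functor to $\FSp$.

That the structure maps are equivalences can be checked on underlying spectra. There it holds because $\langle\lambda_\one,\lambda_\one\rangle=\bS$, and because the linear and bilinear parts of $\cC\otimes\cD$ are tensor products.
\end{proof}

\begin{proposition}\label{prop:THRinv}
The functor $\THR$ is a normal invariant, and it vanishes on $\Ar(\cC)$.
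\end{proposition}

\begin{proof}
It suffices to treat the underlying spectrum $\langle\lambda,\lambda\rangle=\Lambda(w)$. It vanishes when $\lambda=0$. The linear part of $\Ar(\cC)$ is represented by $\lambda\to0$. So the Wu object is $0\to w$, on which the linear part vanishes.

For a Poincar\'e functor $f$, the natural map $\langle x,f^*y\rangle\to\langle f_!x,y\rangle$ is an equivalence. Indeed, for compact $x$ it is the adjunction equivalence $\hom(Dx,f^*y)\simeq\hom(Dfx,y)$. A Karoubi sequence $\cA\xrightarrow{i}\cC\xrightarrow{p}\cE$ gives a cofiber sequence $i_!i^*\to\id\to p^*p_!$ on $\Ind(\cC)$, and hence a cofiber sequence $i_!\lambda_\cA\to\lambda_\cC\to p^*\lambda_\cE$. Apply $\langle\lambda_\cC,-\rangle$ to it. By the equivalence above, the result is the sequence
$$\langle\lambda_\cA,\lambda_\cA\rangle\longrightarrow\langle\lambda_\cC,\lambda_\cC\rangle\longrightarrow\langle\lambda_\cE,\lambda_\cE\rangle$$
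induced by $i$ and $p$. So $\THR$ is localizing.

Finally, let $\cC=\colim\cC_j$ be a directed colimit, with functors $f_j\colon\cC_j\to\cC$ and $f_{jk}\colon\cC_j\to\cC_k$. Then $\lambda=\colim_j(f_j)_!\lambda_j$. Mapping spectra in $\cC$ are colimits of those in the $\cC_k$, so
$$\langle\lambda,\lambda\rangle\simeq\colim_{j\leq k}\,\langle(f_{jk})_!\lambda_j,(f_{jk})_!\lambda_j\rangle.$$
The pairs with $j=k$ are cofinal, which proves that filtered colimits are preserved.
\end{proof}

\begin{notation}
We denote by $F\colon\Motp\to\FSp$ the symmetric monoidal left adjoint induced by $\THR$. It inverts $\one\to\one^{\mathrm n}$.
\end{notation}

\section{Comparison between normal \texorpdfstring{$L$}{L}-theory and \texorpdfstring{$\TCR$}{TCR}}

By \eqref{eq:Lncorep}, the effect of $F$ on mapping spectra is a natural map $c\colon\Ln\to\TCR$. It sends the class $1\in\Ln_0(\one)$ of the tautological Poincar\'e object to the unit of the commutative ring $\pi_0\Gamma(\one)$.

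\begin{theorem}\label{thm:Ln}
The map $c\colon\Ln(\cC)\to\TCR(\cC)$ is an equivalence for every $\cC\in\Catp$.
\end{theorem}

We first construct a natural bijection on $\pi_0$ by the method of \cite{Weiss}. We then show that it differs from $c$ by a unit.

\subsection{Normal objects}

\begin{construction}
Let $\cN(\cC)$ be the $\infty$-category $\Ar(\cC)$ with the Poincar\'e structure
$$(x\to y)\longmapsto Q_{\mathrm{ar}}(x\to y)\times_{\Lambda(x)}\Lambda(y).$$
Its linear part is $\Lambda(y)$. The functor $x\mapsto\id_x$ is an inclusion $\iota\colon\cC\to\cN(\cC)$.
\end{construction}

\begin{lemma}\label{lem:N}\leavevmode
\begin{enumerate}
\item Every normal invariant inverts $\iota$, and $\LL(\cN(\cC))\to\Ln(\cN(\cC))$ is an equivalence.
\item Let $\delta\colon\cC\to\cQ_1(\cC)$ be the inclusion of the constant spans. The Wu object of $\cQ_1(\cC)$ is $\delta w$, and the two end functors $\cQ_1(\cC)\to\cC$ induce the same map on $\pi_0\TCR$.
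\item There is an equivalence $\cQ_1(\cN(\cC))\simeq\cN(\cQ_1(\cC))$ that commutes with the end functors.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The linear part of $\cN(\cC)$ is represented by $\id_\lambda=\iota_!\lambda$, so Remark \ref{rem:normaleq} applies. Moreover $\cN(\cC)^\qd=\Ar(\cC^\qd)$ has trivial $L$-theory.

(2): The linear part $\Lambda(x_0)\times_{\Lambda(x_{01})}\Lambda(x_1)$ is represented by $\delta_!\lambda$. This identifies the Wu object, and shows that $\TCR$ inverts $\delta$. Both end functors are retractions of $\delta$.

(3): Both sides consist of spans of arrows. The two quadratic functors are the same iterated finite limit of values of $Q$, $B$ and $\Lambda$, taken in different orders.
\end{proof}

\begin{notation}
For a map $u\colon w\to z$ in $\Pro(\cC)$, let $W(z,u)$ be the equalizer of $\ell\colon Q(z)\to\Lambda(z)$ and
$$Q(z)\longrightarrow B(z,z)\xrightarrow{\,u^*\,}B(z,w)\simeq\Lambda(z).$$
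This is contravariant in $(z,u)\in\Pro(\cC)_{w/}$, and $W(w,\id)=\TCR(\cC)$.

A Poincar\'e functor $f\colon\cC\to\cD$ induces maps $W(z,u)\to W(fz,\,w_\cD\to fw_\cC\to fz)$, natural in $(z,u)$. The map $\TCR(f)$ is the case $(w_\cC,\id)$, followed by restriction along $w_\cD\to fw_\cC$.
\end{notation}

\begin{lemma}\label{lem:normalobjects}
The space $\Pn(\cN(\cC))$ is naturally equivalent to the space of triples $(x,u,s)$ with $x\in\cC$, $u\colon w\to x$ and $s\in\Omega^\infty W(x,u)$.
\end{lemma}

\begin{proof}
A Poincar\'e object of $\Ar(\cC)$ is a pair $(x,q)$, with underlying arrow $q_\sharp\colon x\to Dx$. A lift to $\cN(\cC)$ consists of a point of $\Omega^\infty\Lambda(Dx)$, that is, a map $v\colon Dx\to\lambda$, together with a homotopy $vq_\sharp\simeq\ell(q)$. Maps $v$ correspond under duality to maps $u\colon w\to x$. The second map in the definition of $W(x,u)$ then sends $q$ to $vq_\sharp$.
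\end{proof}

We call these triples the \emph{normal objects} of $\cC$.

\begin{proposition}\label{prop:bijection}
The assignment $(x,u,s)\mapsto u^*s$ induces a natural bijection
$$\alpha\colon\Ln_0(\cC)\cong\LL_0(\cN(\cC))\longrightarrow\pi_0\TCR(\cC).$$
\end{proposition}

\begin{proof}
The assignment is natural in $\cC$ by the description of $\TCR(f)$ above. By Lemma \ref{lem:N}(3), a bordism in $\cN(\cC)$ is a normal object of $\cQ_1(\cC)$. By naturality and Lemma \ref{lem:N}(2), its two ends have the same image. So $\alpha$ is well defined.

Write $\lambda$ as a filtered colimit of objects $\lambda_j\in\cC$. Then $Q$ is the filtered colimit of the Poincar\'e structures $Q\times_\Lambda\hom(-,\lambda_j)$. The source and target of $\alpha$ preserve filtered colimits. So we may assume that $\lambda$, and hence $w$, lies in $\cC$.

In this case $\sigma(s)=(w,\id,s)$ defines a section of $\alpha$, and it remains to see that $\sigma$ is surjective. Let $(x,u,s)$ be a normal object. Consider the span
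$$z=\big(w\xleftarrow{\ \id\ }w\xrightarrow{\ u\ }x\big)$$
and the map $\bar u=(\id,\id,u)\colon\delta w\to z$. The left leg of $z$ is an equivalence. So evaluation at the right end identifies the values at $z$ of the quadratic functor and the linear part of $\cQ_1(\cC)$ with $Q(x)$ and $\Lambda(x)$. It therefore induces an equivalence $W(z,\bar u)\to W(x,u)$.

Lifting $s$ gives a normal object of $\cQ_1(\cC)$. Its right end is $(x,u,s)$, and its left end has the form $(w,\id,s')$. Thus $(x,u,s)$ is bordant to $\sigma(s')$.
\end{proof}

\subsection{Comparison}

\begin{proof}[Proof of Theorem \ref{thm:Ln}]
Put $e=\alpha(1)\in\pi_0\Gamma(\one)$. The groups $\pi_0\TCR(\cC)$ are modules over this ring, and Poincar\'e functors induce module maps.

Let $a\in\Ln_0(\cC)$. By Lemma \ref{lem:N}(1), the class $\iota_*a$ is represented by a Poincar\'e object of $\cN(\cC)$. That is, $\iota_*a=g_*1$ for a Poincar\'e functor $g\colon\one\to\cN(\cC)$. Naturality of $\alpha$ and $c$ gives
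$$\iota_*\alpha(a)=g_*e=e\cdot g_*c(1)=\iota_*(e\cdot c(a)).$$
Since $\iota_*$ is bijective, $\alpha=e\cdot c$. For $\cC=\one$, surjectivity of $\alpha$ shows that $e$ is a unit. Hence $c$ is bijective on $\pi_0$ for every $\cC$.

Both $\Ln$ and $\TCR$ are localizing and vanish on arrow categories. So \eqref{eq:met} identifies $\pi_nc$ for $\cC$ with $\pi_0c$ for $\cC^{[-n]}$, for every integer $n$.
\end{proof}

The second statement of Theorem \ref{intro:Ln} now follows from Theorem \ref{thm:quoted}(1).

\section{Comparison between normal motives and Frobenius \texorpdfstring{$C_2$}{C2}-spectra}

We now pass from maps out of the unit to the whole $\infty$-category.

\begin{theorem}\label{thm:main}
The functor $F$ induces a symmetric monoidal equivalence $\Motn\to\FSp$. Thus, for every presentable stable $\infty$-category $\cV$, composition with $\THR$ is an equivalence from $\Fun^{\mathrm L}(\FSp,\cV)$ to the $\infty$-category of normal invariants $\Catp\to\cV$.
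\end{theorem}

Essential surjectivity will follow from a single example.

\subsection{A generator}

\begin{construction}\label{con:P}
For a spectrum $X$, let $\cP_X$ be obtained from $\Hyp(\Sp^\omega)$ by adding to its quadratic functor the exact functor represented by
$$(X,\bS)\in\Sp\times\Sp\simeq\Ind(\Sp^\omega\times(\Sp^\omega)^\op).$$
Then $\cP_X^\qd=\Hyp(\Sp^\omega)$. The duality exchanges the two factors, so $\langle\lambda,\lambda\rangle$ is $X\oplus X$ with the flip action. Its Tate construction vanishes. Hence $\THR(\cP_X)$ is $(C_2)_+\otimes X$ with the zero Frobenius. We put $\cP=\cP_\bS$.
\end{construction}

\begin{lemma}\label{lem:generator}
The object $\THR(\cP)$ generates $\FSp$ under colimits and shifts.
\end{lemma}

\begin{proof}
Suppose that $\hom(\THR(\cP),T)=0$. By \eqref{eq:homs}, this spectrum is the fiber of the map $T\to\hom((C_2)_+\otimes\bS,T^{tC_2})$ adjoint to $\varphi_T$. That map is $C_2$-equivariant for the coinduced action on its target. So $T$ is coinduced, and $T^{tC_2}=0$. The same equivalence then gives $T=0$.
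\end{proof}

\subsection{Comparison}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $X\in\Motp$ and $Y\in\Motn$, let $\Theta(X,Y)$ be the fiber of
$$\hom(X,Y)\longrightarrow\hom(FX,FY).$$
We show that it vanishes.

Suppose first that $X=\one$. Both sides preserve colimits in $Y$, since both units are compact. They agree on the generators $\one^{\mathrm n}\otimes U(\cC)$ by Theorem \ref{thm:Ln}. So $\Theta(\one,Y)=0$ for all $Y\in\Motn$.

Next let $X\to X'$ be trace class, with $Z$, $\xi$ and $\epsilon$ as in Definition \ref{def:traceclass}. As $F$ is symmetric monoidal, the two restriction maps factor compatibly as the rows of
\[
\begin{tikzcd}
\hom(X',Y)\ar[r,"\xi"]\ar[d] & \hom(\one,Z\otimes Y)\ar[r,"\epsilon"]\ar[d] & \hom(X,Y)\ar[d]\\
\hom(FX',FY)\ar[r,"F\xi"] & \hom(\one,FZ\otimes FY)\ar[r,"F\epsilon"] & \hom(FX,FY).
\end{tikzcd}
\]
The motive $Z\otimes Y$ is normal, so the middle vertical map is an equivalence. Hence $\Theta(X',Y)\to\Theta(X,Y)$ is null.

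If $X=\colim X_n$ is basic nuclear, then $\Theta(X,Y)=\lim\Theta(X_n,Y)$ is the limit of a tower of null maps, and so it vanishes. By Theorem \ref{thm:rigid}, basic nuclear objects generate $\Motp$ under colimits. So $\Theta(X,Y)=0$ for all $X$, and in particular $F$ is fully faithful on $\Motn$.

Its essential image is therefore closed under colimits and shifts. It contains $\THR(\cP)$, so it is all of $\FSp$ by Lemma \ref{lem:generator}. The last statement is the universal property of $\Motn$.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:formula}
The functor $Z\mapsto\Gamma(Z\otimes\THR(-))$ is an equivalence from $\FSp$ to the $\infty$-category of normal invariants $\Catp\to\Sp$. In particular, for every invariant $E\colon\Catp\to\Sp$ there is a unique $Z\in\FSp$ with a natural cofiber sequence
$$E(\cC^\qd)\longrightarrow E(\cC)\longrightarrow\Gamma(Z\otimes\THR(\cC)).$$
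The underlying spectrum of $Z$ is the cofiber of $E(\Hyp(\Sp^\omega))\to E(\cP)$.
\end{corollary}

\begin{proof}
By Theorems \ref{thm:rigid} and \ref{thm:main}, the $\infty$-category $\FSp$ is rigid. The first claim follows from Theorems \ref{thm:criterion} and \ref{thm:main}. For the second, apply it to the normal invariant $\cC\mapsto\cof(E(\cC^\qd)\to E(\cC))$. Finally, the action on $Z\otimes\THR(\cP)$ is induced, so \eqref{eq:homs} gives $\Gamma(Z\otimes\THR(\cP))\simeq Z^e$.
\end{proof}

For $E=\KGW$ the object $Z$ is the unit, by Theorem \ref{thm:Ln}.

\begin{corollary}\leavevmode
\begin{enumerate}
\item A transformation of normal invariants is an equivalence if and only if it is one on $\cP$. An invariant inverts $\cC^\qd\to\cC$ for every $\cC$ if and only if it inverts the single functor $\Hyp(\Sp^\omega)\to\cP$.
\item A cocone in $\Catp$ is sent to a colimit by every normal invariant if and only if it is sent to a colimit of spectra by $\cC\mapsto\langle\lambda_\cC,\lambda_\cC\rangle$.
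\item On the Poincar\'e structures that refine a fixed duality, every invariant is a $2$-excisive functor.
\item Every spectrum $X$ is an $L$-spectrum: we have $\LL(\cP_X)\simeq X$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) follows from Theorem \ref{thm:main} and Lemma \ref{lem:generator}.

(2) follows from Theorem \ref{thm:main}, because $(-)^e$ is conservative and preserves colimits.

(3): A strongly cocartesian $3$-cube of such structures gives a strongly cocartesian cube of linear parts. The functor $\lambda\mapsto\langle\lambda,\lambda\rangle$ is the diagonal of a biexact functor, so it sends this cube to a cocartesian one. By (2), the cofiber of $E(\cC^\qd)\to E(\cC)$ does the same. The term $E(\cC^\qd)$ is constant on the cube.

(4): The $L$-theory of $\cP_X^\qd=\Hyp(\Sp^\omega)$ vanishes. So $\LL(\cP_X)\simeq\TCR(\cP_X)$ by Theorem \ref{thm:Ln}, and this is $X$ by Construction \ref{con:P} and \eqref{eq:homs}.
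\end{proof}

\end{document}
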